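# Finite-time blow-up from small Hölder data for viscous non-resistive MHD in two and three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the unforced viscous, non-resistive incompressible MHD equations on $\mathbb R^2$ and $\mathbb R^3$ form singularities in finite time, inside their local well-posedness class. The fluid starts from rest. The initial magnetic field is arbitrarily small, compactly supported, Hölder continuous, and smooth away from one point. The magnetic field blows up at the rate $(T_*-t)^{-1/2}$ while the velocity stays bounded. The same datum gives blow-up for Moffatt's magnetic relaxation equations with the Stokes law.

## 1. Introduction

On $\mathbb R^d$, $d\in\{2,3\}$, consider

$$
\begin{aligned}
&\partial_tu+u\cdot\nabla u-\Delta u+\nabla P=B\cdot\nabla B,\\
&\partial_tB+u\cdot\nabla B=B\cdot\nabla u,\qquad \operatorname{div}u=\operatorname{div}B=0 .
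\end{aligned}\tag{1.1}
$$

If resistivity is added, strong solutions are global for $d=2$, and for small data when $d=3$ [ST]. Whether this remains true for (1.1) is a long-standing question.

### Previous results

*Local theory.* System (1.1) has unique local solutions in $H^s$, $s>d/2$ [FMRR]. It is locally well posed in $\dot B^{d/p-1}_{p,1}\times\dot B^{d/p}_{p,1}$ for $1\le p\le 2d$ [CMRR, LTY, LYY].

*Global solutions.* These are known near a nonzero uniform field [LXZ, RWXZ, AZ], and for swirl-free axisymmetric flow with a toroidal field [L].

*Instability.* Norm inflation holds in various spaces outside the local theory [CNY, WYY, BGG, W]. These results do not produce a singularity. For resistive MHD, Dai [D] constructs non-unique solutions that blow up instantaneously, which is a different phenomenon from the breakdown of the unique strong solution.

*Hydrodynamic singularities.* For $d=3$, system (1.1) contains the Navier–Stokes equations. Blow-up with a smooth force was recently obtained for them by OpenAI; see Lei and Ren [LR], who also report an announcement of unforced blow-up by Alpöge and Buckmaster. This gives no information for $d=2$ or for small unforced data, where Navier–Stokes is globally regular.

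*Magnetic relaxation.* Moffatt's model replaces the momentum equation by $(-\Delta)^\gamma u+\nabla P=B\cdot\nabla B$. On the torus, Beekie, Friedlander and Vicol [BFV] proved global regularity for $\gamma>d/2+1$, and Tan [T] treated rough data in that range. The physical case $\gamma=1$ was left open.

To my knowledge, no finite-time singularity of (1.1) was known in any well-posedness class for $d=2$, or for small data when $d=3$.

### New results

Let $d<p\le 2d$ and $d/p<s<1$. Write $W=W^{s,p}(\mathbb R^d)$, with

$$
\|f\|_W^p=\|f\|_p^p+\int|h|^{-d-sp}\|f(\cdot+h)-f\|_p^p\,dh .
$$

This space embeds in $C^{s-d/p}$ and in $\dot B^{d/p}_{p,1}$. A *strong solution* on $[0,T)$ is a distributional solution of the initial value problem such that, on every $[0,T']$ with $T'<T$,

$$
u\in L^\infty_tL^2,\qquad \nabla u\in L^2_tL^2\cap L^p_tW,\qquad B\in L^\infty_t(L^2\cap W).
$$

Strong solutions are unique (Lemma 6).

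**Theorem 1.** *Let $d\in\{2,3\}$ and $d<p\le 2d$. There exist $s\in(d/p,1)$, constants $\mu_0,C>0$, and a compactly supported divergence-free field*
$$b\in W^{s,p}(\mathbb R^d)\cap C^\infty(\mathbb R^d\setminus\{0\})$$
*with the following property. For every $0<\mu\le\mu_0$, the strong solution of (1.1) with data $(u_0,B_0)=(0,\mu b)$ has a finite maximal existence time $T_*\in[C^{-1}\mu^{-2},C\mu^{-2}]$. For $0\le t<T_*$,*

$$
\frac{1}{C(T_*-t)}\le\|B(t)\|_\infty^2\le\frac{C}{T_*-t},\qquad
\|\nabla u(t)\|_\infty\le\frac C{T_*-t}. \tag{1.2}
$$

*Moreover $\|u(t)\|_\infty\le C\mu^2$, and $B$ stays bounded outside every neighbourhood of the origin.*

Let $G$ be the fundamental solution of the steady Stokes system. Moffatt's model with $\gamma=1$ is

$$
\partial_tB+u\cdot\nabla B=B\cdot\nabla u,\qquad u=G*\operatorname{div}(B\otimes B),\qquad\operatorname{div}B=0. \tag{1.3}
$$

For strong solutions of (1.3), we replace the condition $u\in L^\infty_tL^2$ by the condition that $B$ has bounded support on each $[0,T']$.

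**Theorem 2.** *For the same $b$, the unique strong solution of (1.3) with $B_0=b$ has a finite maximal existence time $T_*$ and satisfies (1.2).*

The proof also gives $C_c^\infty$ data, uniformly small in $W$, whose smooth solutions of (1.1) reach arbitrarily large values of $\|B\|_\infty$ within a fixed time. So no global a priori bound in terms of these norms of the data can hold, even for smooth solutions.

The Hölder exponent $s-d/p$ is small. We do not claim blow-up from $C^\infty$ data, or from data in $H^s$ with $s>d/2$.

### The method

The method has some resemblance to Wang's norm inflation argument [W]. Wang pairs a high-frequency packet with a slowly varying field in the stretching term $B\cdot\nabla u$. The polarization is chosen so that one scalar component of the response has a fixed sign. The remainder is estimated in a scale-critical norm, after the slowly varying flow is subtracted.

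Here the two fields have the opposite roles. The packet is placed in $B$, where it does not diffuse, and the slowly varying field is the velocity. The signed scalar is the strain that the packet induces at the origin. Once a packet has been stretched past a threshold, its tension *increases* this strain. The increased strain pushes a smaller packet past its threshold, and so on. The waiting times are summable.

Several ideas are borrowed from work on the Euler equations:

- accumulation of strain at a hyperbolic point [KS, BL];
- the use of a small Hölder exponent to weaken self-interaction [E];
- spatially separated layers [CMZ];
- oscillations that realize a prescribed stress [DS];
- differentiation along a transported vector field [Ch].

## 2. Preliminaries

**Rescaling.** For $0<\kappa\le1$ we study

$$
\kappa(\partial_tu+u\cdot\nabla u)-\Delta u+\nabla P=B\cdot\nabla B,\qquad
\partial_tB+u\cdot\nabla B=B\cdot\nabla u, \tag{2.1}
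$$

with both fields divergence free. If $\kappa=\mu^2$, then $(\mu^2u(\mu^2t,x),\,\mu B(\mu^2t,x))$ solves (1.1).

**Smooth solutions.** For data in $H^m$, $m>d/2$, there is a unique local solution, whose lifespan is bounded below in terms of the norm of the data [FMRR]. For integer $m$, the Moser product inequalities give

$$
\frac d{dt}\big(\kappa\|u\|_{H^m}^2+\|B\|_{H^m}^2\big)\le C_m\big(\|\nabla u\|_\infty+\|B\|_\infty^2\big)\big(\kappa\|u\|_{H^m}^2+\|B\|_{H^m}^2\big).
$$

Here the terms $\|B\|_\infty\|B\|_{H^m}\|\nabla u\|_{H^m}$ have been absorbed using the viscosity. Thus a solution with $C_c^\infty$ data stays smooth as long as $\nabla u$ and $B$ stay bounded.

**The Stokes operator.** Let $\mathbb P$ be the Leray projector and $\Gamma(\tau,x)$ the kernel of $e^{\tau\Delta}\mathbb P$. The solution of $\kappa\partial_tf-\Delta f=\mathbb PF$ with $f(0)=0$ is

$$
\mathcal SF(t)=\int_0^{t/\kappa}\Gamma(\tau)*F(t-\kappa\tau)\,d\tau .
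$$

We use the classical Oseen kernel bounds and maximal regularity [Le]. For $l\ge1$ and $1\le q\le r\le\infty$,

$$
|\nabla^l\Gamma(\tau,x)|\le C_l(\tau+|x|^2)^{-\frac{d+l}2},\qquad
\|\nabla^l\Gamma(\tau)*f\|_r\le C_l\,\tau^{-\frac l2-\frac d2(\frac1q-\frac1r)}\|f\|_q. \tag{2.2}
$$

For $1<q<\infty$,

$$
\|\nabla^2\mathcal SF\|_{L^q_{t,x}}\le C_q\|F\|_{L^q_{t,x}},\qquad
\|\nabla\mathcal S\operatorname{div}F\|_{L^q_{t,x}}\le C_q\|F\|_{L^q_{t,x}}. \tag{2.3}
$$

By rescaling time, $C_q$ is independent of $\kappa$ and of the time interval.

Put $K_{ab}=\partial_1\partial_b\Gamma_{1a}$. Since $\Gamma$ is even in $x$,

$$
\partial_1\big(\mathcal S\operatorname{div}(B\otimes B)\big)^1(t,0)=\int_0^{t/\kappa}\!\!\int K_{ab}(\tau,x)\,(B^aB^b)(t-\kappa\tau,x)\,dx\,d\tau. \tag{2.4}
$$

For $x\neq0$ let $K(x)=\int_0^\infty K_{11}(\tau,x)\,d\tau=\partial_1^2G_{11}(x)$. We have $G_{11}=\frac1{4\pi}(-\log|x|+x_1^2/|x|^2)$ for $d=2$, and $G_{11}=\frac1{8\pi}(1/|x|+x_1^2/|x|^3)$ for $d=3$. With $\varphi$ the polar angle, this gives

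$$
K=\frac{\cos4\varphi}{4\pi|x|^2}\quad(d=2),\qquad
K=\frac1{8\pi}\partial_1\Big(\frac{x_1}{|x|^3}-\frac{3x_1^3}{|x|^5}\Big)\quad(d=3). \tag{2.5}
$$

**Symmetry.** Write $x=(x_1,x')$ and $f=(f^1,f')$. Set

$$
\theta=\frac1{d-1},\qquad H=\operatorname{diag}(1,-\theta,\dots,-\theta),\qquad D_w=e^{wH}.
$$

Note that $\det D_w=1$. Call a vector field *symmetric* if it is equivariant under $O(1)\times O(d-1)$.

Let $f$ be symmetric, $C^1$ and divergence free. Then $f^1=0$ on $\{x_1=0\}$, $f'=0$ on $\{x'=0\}$, $f'$ is parallel to $x'$, and $\nabla f(0)=\partial_1f^1(0)H$. For $x_1\ne0$ and $x'\neq0$, the mean value theorem gives

$$
N[f](x):=|\nabla f(x)|+\frac{|f^1(x)|}{|x_1|}+\frac{|f'(x)|}{|x'|}\le3\sup_{|\bar x|\le|x|}|\nabla f(\bar x)|. \tag{2.6}
$$

## 3. A profile with positive feedback

Fix once and for all a nonzero odd $\phi\in C_c^\infty(\mathbb R)$ with $|\phi|\le1$, supported in $1\le|y_1|\le2$.

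**Lemma 3.** *There are $c_0\in(0,1]$ and $C$, depending only on $d$, with the following property. For every $M\ge1$ there is $\eta\in C_c^\infty((0,\infty))$ with $0\le\eta\le1$ such that, for all $0\le w\le M$,*

$$
g(w):=\frac{e^{2w}}2\int K(D_wy)\,\phi(y_1)^2\eta(|y'|)^2dy\ge2c_0,
$$

$$
e^{2w}\int|D_wy|^{-d}\phi(y_1)^2\eta(|y'|)^2dy\le C.
$$

*Proof.* If $L$ is homogeneous of degree $-d$, the substitution $y_1=x_1$, $y'=e^{(1+\theta)w}x'$ gives

$$
e^{2w}\int L(D_wy)\phi^2\eta^2dy=\int L(x)\phi(x_1)^2\nu_w(x')\,dx,\qquad \nu_w(x')=e^{2w}\eta\big(e^{(1+\theta)w}|x'|\big)^2.
$$

For $d=2$, take a fixed nonzero $\eta$ supported in $(1/8,1/4)$. For $w\ge0$, the function $\nu_w$ has constant mass and is supported in $|x'|\le1/4$. On the support of the integrand, $\cos4\varphi\ge\cos1$ and $1\le|x|\le3$. Both bounds follow.

For $d=3$, let $\mathrm B$ denote the Beta function. We have
$$\int_{\mathbb R^2}(1+|y|^2)^{-a}|y|^{-4/3}dy=\pi\mathrm B(\tfrac13,a-\tfrac13),\qquad \mathrm B(\tfrac13,\tfrac{13}6)=\tfrac79\mathrm B(\tfrac13,\tfrac76).$$
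So for $x_1>0$, formula (2.5) yields

$$
\int_{\mathbb R^2}K(x)|x'|^{-4/3}dx'=\partial_1\Big(-\tfrac16\mathrm B(\tfrac13,\tfrac76)\,x_1^{-4/3}\Big)>0 .
$$

Since $K$ is even in $x_1$, the absolutely convergent integral $I=\int K\phi^2|x'|^{-4/3}dx$ is positive. Fix a small $r_0$ such that the integral of $|K|\phi^2|x'|^{-4/3}$ outside $\{2r_0\le|x'|\le1/r_0\}$ is at most $I/2$.

Let $\eta(r)=(r_0/r)^{2/3}\chi(r)$, where $\chi\in C_c^\infty((r_0,\infty);[0,1])$ equals one on $[2r_0,e^{3M/2}/r_0]$. Then $\nu_w\le r_0^{4/3}|x'|^{-4/3}$, with equality for $2r_0\le|x'|\le1/r_0$. Hence $g\ge r_0^{4/3}I/4$. The second bound holds because $|x|^{-3}\phi^2|x'|^{-4/3}$ is integrable. ∎

## 4. The cascade

For parameters $\beta,\varepsilon\in(0,1)$ and integers $k\ge0$, put

$$
z_k=\varepsilon k,\qquad\sigma_k=\varepsilon e^{\beta z_k},\qquad\omega_k=\beta^{-1}-z_k .
$$

In the application, $\lambda_k$ below is the strain induced by packet $k$, and $e^{w_k}$ measures how far that packet has been stretched.

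**Lemma 4.** *Let $0<c_0\le1\le C_0$ and $0<\beta\le c_0/(100C_0)$. There are $M,C_\beta\ge1$, depending only on these numbers, such that the following holds when $\varepsilon$ is small in terms of them and $t_0>0$ is small in terms of them and $\varepsilon$.*

*Let $J$ satisfy $\omega_J\le-1$. Let $\lambda_0,\dots,\lambda_J$ be continuous on $[0,T]$, and set*

$$
w_k(t)=\omega_k+\sum_{j<k}\int_0^t\lambda_j. \tag{4.1}
$$

*Assume that $w_J<0$ on $[0,T)$ and that, for all $k\le J$,*

$$
|\lambda_k|\le C_0\sigma_k\min(1,e^{w_k}),\qquad
\lambda_k(t)\ge c_0\sigma_k\ \text{ if }t>t_0\text{ and }w_k(t)>0. \tag{L}
$$

*Then the following hold on $[0,T]$.*

*(a) $T\le C_\beta$, $\ w_k\le M$, $\ |w_{k+1}-w_k|\le1$, $\ |\dot w_k|\le C_0\beta^{-1}e^{\beta z_k}$, and $\int_0^T(\dot w_k)_-\le\varepsilon$.*

*(b) $\int_0^T\sigma_ke^{w_k/2}dt\le C_\beta\varepsilon$.*

*(c) $\sum_k\sigma_ke^{w_k(t)}\le C_\beta/(T-t)$.*

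*(d) If $w_J(T)=0$, then for each $t$ there is $k$ with $w_k(t)>0$ and $\sigma_k\ge C_\beta^{-1}\varepsilon\,(T-t+e^{-\beta z_J})^{-1}$.*

*Proof.* The bound on $|\dot w_k|$ follows from $\sum_{j<k}\sigma_j\le\beta^{-1}e^{\beta z_k}$.

**Initial interval.** As long as $w_k\le\omega_k+1$ for all $k$, we have $\sum_k\sigma_k(e^{w_k}+e^{w_k/2})\le C_\beta$. For small $t_0\le\varepsilon$, a continuity argument therefore gives

$$
\sum_k\int_0^{\min(t_0,T)}|\lambda_k|\le\frac\varepsilon8. \tag{4.2}
$$

This proves the lemma if $T\le t_0$, so assume $T>t_0$.

By (4.2), (L) and induction on $k$, every $w_k$ with $\omega_k>\varepsilon/8$ stays positive on $[0,T]$. Consequently $w_m(t)\le0$ implies $e^{\beta z_m}\ge e^{7/8}>2$.

**Monotonicity.** We claim that $\dot w_k\ge0$ on $(t_0,T]$, and that whenever $t>t_0$ and $w_k(t)\le0$,

$$
\dot w_k\ge\frac{c_0}{8\beta}e^{\beta z_k+2\beta w_k},\qquad\int_0^t|\lambda_k|\le\frac\varepsilon2. \tag{4.3}
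$$

Since $w_{k+1}-w_k=-\varepsilon+\int_0^t\lambda_k$, the claim for $k$ and (4.2) imply

$$
-\tfrac32\varepsilon\le w_{k+1}(t)-w_k(t)\le-\tfrac12\varepsilon\qquad\text{if }w_k(t)\le0\text{ or }t\le t_0. \tag{4.4}
$$

Assume the claim for all indices below $k$, and fix $t>t_0$. If $w_j(t)>0$ for all $j\le k$, then $\dot w_k(t)\ge0$ by (L).

Otherwise let $m\le k$ be the least index with $w_m(t)\le0$. By (4.4), $w_j\le-(z_j-z_m)/2$ for $m\le j\le k$. Therefore

$$
\sum_{j=m}^{k}\sigma_je^{w_j}\le\frac{\varepsilon e^{\beta z_m}}{1-e^{-\varepsilon/4}}\le5e^{\beta z_m},\qquad
\sum_{j<m}\sigma_j\ge\frac{e^{\beta z_m}-1}{2\beta}\ge\frac{e^{\beta z_m}}{4\beta}. \tag{4.5}
$$

By (L),
$$\dot w_k\ge\Big(\frac{c_0}{4\beta}-5C_0\Big)e^{\beta z_m}\ge\frac{c_0}{8\beta}e^{\beta z_m}.$$
This proves monotonicity. Since $z_m\ge z_k+2w_k$, it also proves the first inequality in (4.3).

If $w_k(t)\le0$, then $w_k\le0$ on $[t_0,t]$, so

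$$
\int_{t_0}^t\sigma_ke^{w_k/2}\le\frac{8\beta\varepsilon}{c_0}\int_{t_0}^t\dot w_ke^{w_k/4}\le\frac{32\beta\varepsilon}{c_0}. \tag{4.6}
$$

Hence $\int_0^t|\lambda_k|\le\varepsilon/8+32C_0\beta\varepsilon/c_0\le\varepsilon/2$. The claim follows by induction. With (4.2), it gives the bound on $(\dot w_k)_-$.

**Threshold times.** Let $t_k$ be the first time in $[t_0,T]$ at which $w_k\ge0$, and let $t_k=T$ if there is none. This agrees with the given $t_0$ when $k=0$. By (4.4), $t_0\le t_1\le\dots\le t_J=T$. By monotonicity and (4.3), $w_k>0$ on $(t_k,T]$.

If $t_k<t_{k+1}$, then (4.4) at time $t_k$ shows that $-\frac32\varepsilon\le w_{k+1}\le0$ on $[t_k,t_{k+1}]$. So (4.3) gives $t_{k+1}-t_k\le C_\beta\varepsilon e^{-\beta z_k}$. Summing,

$$
T-t_k\le C_\beta e^{-\beta z_k}. \tag{4.7}
$$

In particular $T\le C_\beta$, and
$$w_k\le\beta^{-1}+1+C_0\beta^{-1}e^{\beta z_k}(T-t_k)\le M$$
for a suitable $M$.

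To prove (b), split the integral at $t_0$ and $t_k$, and use $t_0\le\varepsilon$, (4.6) and (4.7). It follows that $|w_{k+1}-w_k|\le\varepsilon+C_0C_\beta\varepsilon\le1$, which completes (a).

**Rates.** Statement (c) is clear for $t\le t_0$. For $t\ge t_0$, let $m\ge1$ be the least index with $w_m(t)\le0$. Then $t_{m-1}\le t\le t_m$. By (4.5) and (4.7),

$$
\sum_k\sigma_ke^{w_k}\le(e^M\beta^{-1}+5)e^{\beta z_m}\le \frac{C_\beta}{T-t}.
$$

Suppose now that $w_J(T)=0$. By (4.4) every threshold is reached, so $w_k(t_k)=0$ for $k\ge m$. For $m\le k<J$ we then have $w_{k+1}(t_k)\le-\varepsilon/2$, and hence $t_{k+1}-t_k\ge\frac{\beta\varepsilon}{2C_0}e^{-\beta z_{k+1}}$. Summing gives

$$
e^{-\beta z_m}\le C_\beta\,(T-t+e^{-\beta z_J}).
$$

Thus (d) holds with $k=m-1$. For $t<t_0$, take $k=0$ and use the last inequality at time $t_0$, where $z_m\le\beta^{-1}+2$. ∎

## 5. The initial field

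Let $c_0$ be given by Lemma 3. Let $C_0\ge1$ be a constant depending only on $d$, specified in Step 5 of Section 6. Choose the remaining parameters in the following order.

1. Set $\beta=\min\{c_0/(100C_0),\,1-d/p\}$. Take $M$ from Lemma 4, and then $\eta$ from Lemma 3.
2. With $\operatorname{supp}\eta\subset[r_-,r_+]$ and $r_->0$, set $R=200\,r_+/r_-$ and $Q=\{1\le|y_1|\le2,\ r_-\le|y'|\le r_+\}$.
3. Take $\delta>0$ small.
4. Take $\varepsilon\le\delta$ small.
5. Take $\kappa_0$ small. For $0<\kappa\le\kappa_0$, set $t_0=\kappa^{1/2}$.

In Sections 5 and 6, $C$ depends only on $d$. The constants $C_M$, $c_M$ and those in $O_M(\cdot)$ may also depend on the choices in items 1 and 2. The constant $A$ may depend on items 1 to 3. **None of them depends on $\varepsilon$, $\kappa$, $k$ or $J$.**

Put $\rho_k=R^{-k}$, $n_k=\delta^{-1}e^{(1+\theta)z_k}$, and

$$
V_k(y')=\frac{\eta(|y'|)\sin(n_k|y'|)}{n_k}\frac{y'}{|y'|},\qquad a_k(y)=\phi(y_1)\eta(|y'|)\cos(n_k|y'|).
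$$

Define the packets $b_k$ by

$$
b_k(\rho_kD_{\omega_k}y)=\sigma_k^{1/2}D_{\omega_k}\big(\phi\operatorname{div}_{y'}V_k,\ -(\partial_1\phi)V_k\big),\qquad\text{and let}\quad b=\sum_{k\ge0}b_k .
$$

Each $b_k$ is smooth, symmetric and divergence free. It is supported in $\rho_kD_{\omega_k}Q$, which has volume $|Q|\rho_k^d$. These sets have disjoint $x_1$-ranges and shrink to the origin.

Since $n_k\ge\delta^{-1}$ and $n_ke^{(1+\theta)\omega_k}=\delta^{-1}e^{(1+\theta)/\beta}$, direct differentiation gives

$$
\sigma_k^{-1/2}e^{-\omega_k}b_k(\rho_kD_{\omega_k}y)=a_k(y)e_1+O_M(\delta),\qquad|\nabla b_k|\le A\sigma_k^{1/2}\rho_k^{-1}. \tag{5.1}
$$

We may therefore fix a constant $A_1\ge1$, of the same type as $A$, such that

$$
\|b_k\cdot\nabla b_k\|_6\le\tfrac14A_1\sigma_ke^{\omega_k}\rho_k^{d/6-1}. \tag{5.2}
$$

Interpolating between $L^p$ and $W^{1,p}$ gives

$$
\|b_k\|_{W^{s,p}}\le C_{s,p}A\exp\Big(k\big[(\tfrac\beta2-1+s)\varepsilon+(s-\tfrac dp)\log R\big]\Big).
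$$

The bracket is negative at $s=d/p$. Once $\varepsilon$ is chosen, fix $s\in(d/p,1)$ for which it is still negative. Then $\sum b_k$ converges in $W$. The field $b$ is compactly supported, smooth away from the origin, and independent of $\kappa$.

## 6. Uniform estimates for finitely many packets

**Proposition 5.** *Let $0<\kappa\le\kappa_0$ and $\omega_J\le-1$. The smooth solution of (2.1) with data $(0,\sum_{k\le J}b_k)$ exists on an interval $[0,T_J]$ with $0<T_J\le A$, on which*

$$
\|u\|_6+\|u\|_\infty\le A,\qquad\|\nabla u\|_\infty+\|B\|_\infty^2\le\frac A{T_J-t},\qquad
\|B\|_\infty^2\ge\frac{\varepsilon}{A\,(T_J-t+e^{-\beta z_J})}.
$$

*Moreover $B$ is supported in $|x|\le A$, and $|B(t,x)|\le A|x|^{-\varepsilon}$.*

*Proof.* By uniqueness the solution is symmetric. Let $X(t,\cdot)$ be the flow of $u$, and define

$$
B_k(t,X(t,x))=\nabla X(t,x)\,b_k(x),\qquad X_k(t,y)=X(t,\rho_kD_{\omega_k}y),\qquad\Omega_k(t)=X_k(t,Q).
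$$

Then $B=\sum B_k$. The $B_k$ are divergence free and supported in the disjoint sets $\Omega_k(t)$, of volume $|Q|\rho_k^d$. Hence, exactly,

$$
u=\sum_{k\le J}u_k+v,\qquad u_k=\mathcal SF_k,\qquad F_k=B_k\cdot\nabla B_k,\qquad v=-\kappa\,\mathcal S(u\cdot\nabla u).
$$

All these fields are symmetric. Define $\lambda_k$ by $\nabla u_k(t,0)=\lambda_k(t)H$, and define $w_k$ by (4.1).

The reference flow for packet $k$ is the linear field $\dot w_kHx$ generated by the larger packets. We measure the deviation from it by

$$
E_k(t)=\sup_{\Omega_k(t)}N[u-\dot w_kHx].
$$

Assume that on $[0,T]$ the solution is smooth, that $w_J<0$ on $[0,T)$, and that for all $k\le J$,

$$
\text{(L) holds},\qquad\int_0^TE_k\le\delta,\qquad\|F_k(t)\|_6\le A_1\sigma_ke^{w_k(t)}\rho_k^{d/6-1}. \tag{6.1}
$$

This is true for small $T$, by (5.2) and $\lambda_k(0)=0$. We will strictly improve all three conditions.

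Lemma 4 applies. With $h_k=\sigma_ke^{w_k/2}$, it gives

$$
\int_0^Th_k\le A\varepsilon,\qquad w_k\le M,\qquad|w_j-w_k|\le|j-k|,\qquad w_k(t')\le w_k(t)+\varepsilon\quad(t'\le t). \tag{6.2}
$$

Since $\rho_k^2e^{\beta z_k}\le1$, for small $\kappa_0$ it also gives

$$
|w_k(t)-w_k(t')|\le\delta\qquad\text{if }|t-t'|\le\kappa^{1/2}\rho_k^2. \tag{6.3}
$$

**Step 1. Position and polarization.** Integrating the equations for $\log|X_k^1|$ and $\log|X_k'|$ gives

$$
X_k(t,y)=\rho_k\big(e^{w_k+r_1}y_1,\ e^{-\theta w_k+r_2}y'\big),\qquad|r_1|,|r_2|\le\delta. \tag{6.4}
$$

Along these trajectories, $\nabla u=\dot w_kH+\mathcal E$ with $|\mathcal E|\le E_k$. The diagonal matrix $H-I$ has entries in $[-2,0]$, and $\int(\dot w_k)_-\le\delta$. Hence

$$
\dot\zeta=\big(\dot w_k(H-I)+\mathcal E\big)\zeta+f\quad\Longrightarrow\quad|\zeta(t)|\le e^{3\delta}\Big(|\zeta(0)|+\int_0^t|f|\Big). \tag{6.5}
$$

The vector $Z_k(t,y)=\sigma_k^{-1/2}e^{-w_k}B_k(t,X_k)$ solves this equation with $f=0$. Since $(H-I)e_1=0$, the vector $Z_k-a_ke_1$ solves it with $f=a_k\mathcal Ee_1$. By (5.1), for small $\delta$,

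$$
Z_k=a_ke_1+O_M(\delta),\qquad|Z_k|\le2. \tag{6.6}
$$

In particular, $\|B\otimes B\|_q\le A\sum_k\sigma_k\rho_k^{d/q}\le A$ for $1\le q\le6$.

**Step 2. Convection.** We have $u=\mathcal S\operatorname{div}(B\otimes B-\kappa u\otimes u)$. Let $Y(t)=\sup_{[0,t]}(\|u\|_6+\|u\|_\infty)$. For the magnetic term, use (2.2) with $q=6$ when $\tau\le1$ and with $q=1$ when $\tau\geq1$. This gives

$$
Y\le A\int_0^\infty\min(\tau^{-3/4},\tau^{-4/3})\,d\tau+C\kappa Y^2\int_0^{T/\kappa}\tau^{-1/2}d\tau\le A+A\kappa^{1/2}Y^2 .
$$

Since $Y$ is continuous and $Y(0)=0$, we get $Y\le A$ for small $\kappa_0$.

By (2.3), $\|\nabla u\|_{L^6_{t,x}}\le A$, and so $\|u\cdot\nabla u\|_{L^6_{t,x}}\le A$. Then (2.3), (2.2) and Hölder's inequality in time give

$$
\|\nabla^2v\|_{L^6_{t,x}}\le A\kappa,\qquad
\|\nabla v(t)\|_\infty\le C\int_0^t\Big(\frac{t-t'}\kappa\Big)^{-\frac12-\frac d{12}}\|u\cdot\nabla u\|_6\,dt'\le A\kappa^{1/2}. \tag{6.7}
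$$

Here we used $\frac65(\frac12+\frac d{12})<1$.

**Step 3. Deviation from the reference flow.** By (6.1) and (6.2), for $t'\le t$ and $q\in\{1,6\}$,
$$\|F_j(t')\|_q\le A\sigma_je^{w_j(t)}\rho_j^{d/q-1}.$$
Apply (2.2) with $q=6$ for $\tau\le\rho_j^2$ and with $q=1$ for $\tau\ge\rho_j^2$. For the Hölder seminorm, interpolate between $l=1$ and $l=2$; the resulting singularity $\tau^{-5/8-d/12}$ is integrable. We obtain

$$
\|\nabla u_j(t)\|_\infty+\rho_j^{1/4}[\nabla u_j(t)]_{C^{1/4}}\le A\sigma_je^{w_j(t)}. \tag{6.8}
$$

In particular $N[u_k]\le Ah_k$.

*Larger packets, $j<k$.* On $\Omega_k(t)$, (6.4) and (6.2) give

$$
|x|\le C_M\rho_ke^{-\theta w_k}\le C_M(e/R)^{k-j}\rho_je^{-\theta w_j}. \tag{6.9}
$$

By (2.6) and (6.8), $N[u_j-\lambda_jHx]\le A(e/R)^{(k-j)/4}h_j$ on $\Omega_k(t)$.

*Smaller packets, $j>k$.* Let $x\in\Omega_k(t)$ and $\tilde x\in\Omega_j(t-\kappa\tau)$. By (6.4), $|x'|\ge c_M\rho_k$. If $\tau\le\rho_k^2$, then (6.2)–(6.4) give

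$$
|\tilde x'|\le e^{3\delta}\frac{r_+}{r_-}\Big(\frac eR\Big)^{j-k}|x'|\le\frac{|x'|}2 .
$$

So for all $\tau$, and every point $\bar x$ with $\bar x'=x'$,
$$\tau+|\bar x-\tilde x|^2\ge c_M(\tau+\rho_k^2).$$
Also $\|B_j(t-\kappa\tau)\|_2^2\le Ah_j(t)\rho_j^d$. Writing $F_j=\operatorname{div}(B_j\otimes B_j)$ and using the pointwise bound in (2.2), we find

$$
|\nabla^lu_j(t,\bar x)|\le Ah_j(t)\,\rho_k^{1-l}R^{-d(j-k)},\qquad l=0,1,2. \tag{6.10}
$$

Hence $N[u_j](x)\le AR^{-d(j-k)}h_j$. For the term $|u_j^1|/|x_1|$ we used $l=1$ on the segment from $(0,x')$ to $x$. For the term $|u_j'|/|x'|$ we used $l=0$.

Summing over $j$ and using (6.7) and (6.2),

$$
\int_0^TE_k\le A\sum_j(e/R)^{|j-k|/4}\int_0^Th_j+A\kappa^{1/2}\le A(\varepsilon+\kappa^{1/2})\le\frac\delta2,
$$

provided $\varepsilon$ and $\kappa_0$ are small.

**Step 4. The Lorentz force.** The operator $B_k\cdot\nabla$ commutes with $\partial_t+u\cdot\nabla$. Therefore

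$$
(\partial_t+u\cdot\nabla)F_k=F_k\cdot\nabla u+B_k^aB_k^b\,\partial_a\partial_bu .
$$

Apply (6.5) to $e^{-w_k}F_k$ along trajectories. Using (5.2), (6.6) and incompressibility, we get

$$
\frac{\|F_k(t)\|_6}{\sigma_ke^{w_k(t)}\rho_k^{d/6-1}}\le\frac{A_1}2+C\rho_k^{1-d/6}\int_0^Te^{w_k}\|\nabla^2u\|_{L^6(\Omega_k)}\,dt'. \tag{6.11}
$$

By (6.1), (6.2) and (2.3),

$$
\|e^{w_k}\|_{L^{6/5}_t}\le A\Big(\frac\varepsilon{\sigma_k}\Big)^{5/6},\qquad
\|\nabla^2u_j\|_{L^6_{t,x}}\le A\sigma_j\rho_j^{d/6-1}\Big(\frac\varepsilon{\sigma_j}\Big)^{1/6}.
$$

The contributions to the last term of (6.11) are therefore bounded as follows.

- For $j\le k$, by Hölder's inequality and $\sigma_j\le\sigma_k$, the field $u_j$ contributes at most $A\varepsilon R^{-(k-j)/2}$.
- For $j>k$, by (6.10), it contributes at most $A\varepsilon R^{-d(j-k)}$.
- By (6.7), $v$ contributes at most $A\kappa$.

The right side of (6.11) is thus at most $A_1/2+A(\varepsilon+\kappa)\le\frac34A_1$.

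**Step 5. Size and sign of the induced strain.** We use (2.4) for $B_k$. Put $t'=t-\kappa\tau$ and $\ell=\rho_ke^{w_k(t')}$. On $\Omega_k(t')$ we have $\ell/2\le|x_1|\le4\ell$ and $|B_k|^2\le4\sigma_k\ell^2\rho_k^{-2}$. Integrating (2.2) over all $x'$ gives

$$
\int|K_{ab}(\tau,x)|\,|B_k(t',x)|^2dx\le C\sigma_k\rho_k^{-2}(1+\tau/\ell^2)^{-3/2}.
$$

The right side increases with $\ell$, and $\ell\le2\rho_ke^{w_k(t)}$ by (6.2). Integration in $\tau$ yields

$$
|\lambda_k(t)|\le C\sigma_ke^{2w_k(t)}. \tag{6.12}
$$

Now suppose that $w:=w_k(t)\in[0,M]$. In (2.4), substitute $x=X_k(t',y)$ and rescale $\tau$ by $\rho_k^2$. With $t'=t-\kappa\rho_k^2\tau$ and $\tau_*=t/(\kappa\rho_k^2)$, this gives

$$
\frac{\lambda_k(t)}{\sigma_k}=\int_0^{\tau_*}\!\!\int_QK_{ab}\big(\tau,\rho_k^{-1}X_k(t',y)\big)\,e^{2w_k(t')}(Z_k^aZ_k^b)(t',y)\,dy\,d\tau .
$$

Since $|K_{ab}|\le C\tau^{-2}$ for $\tau\ge1$, the range $\tau\ge\kappa^{-1/2}$ contributes $O_M(\kappa^{1/2})$. The same is true of that range in (6.13) below.

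For $\tau\le\kappa^{-1/2}$, (6.3) and (6.4) give $|w_k(t')-w|\le\delta$ and $\rho_k^{-1}X_k(t',y)=D_wy+O_M(\delta)$. On the segment between these two points $|x_1|\ge1/2$, so there $|K_{ab}|+|\nabla K_{ab}|\le C(1+\tau)^{-2}$. Together with (6.6), this gives

$$
\frac{\lambda_k(t)}{\sigma_k}=e^{2w}\int_0^{\tau_*}\!\!\int K_{11}(\tau,D_wy)\,a_k(y)^2\,dy\,d\tau+O_M(\delta+\kappa^{1/2}). \tag{6.13}
$$

We have $\int_0^\infty|K_{11}(\tau,x)|\,d\tau\le C|x|^{-d}$. So the second bound in Lemma 3 gives $|\lambda_k|\le C\sigma_k$ for small $\delta$ and $\kappa_0$. Combined with (6.12), this proves

$$
|\lambda_k|\le C'\sigma_k\min(1,e^{w_k}),
$$

where $C'\ge1$ depends only on $d$, and in particular not on $C_0$, $\beta$ or $M$. **We take $C_0=2C'$.**

If in addition $t\ge t_0=\kappa^{1/2}$, then $\tau_*\ge\kappa^{-1/2}$, and we may replace $\tau_*$ by $\infty$ in (6.13). Write
$$a_k^2=\tfrac12\phi^2\eta^2\big(1+\cos(2n_k|y'|)\big).$$
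One integration by parts in $|y'|$ shows that the oscillatory part contributes $O_M(1/n_k)=O_M(\delta)$. By Lemma 3,

$$
\frac{\lambda_k(t)}{\sigma_k}=g(w)+O_M(\delta+\kappa^{1/2})\ge\frac32c_0\qquad\text{whenever }t\ge t_0\text{ and }w_k(t)\ge0. \tag{6.14}
$$

**Step 6. Conclusion.** Let $T_J$ be the supremum of the times $T$ for which the bootstrap assumptions hold. Lemma 4 gives $T_J\le A$.

For fixed $J$, estimates (6.6)–(6.8) bound $B$ and $\nabla u$ on $[0,T_J)$. So the solution is smooth beyond $T_J$, and the assumptions hold for $T=T_J$.

Steps 3–5 improve each of the finitely many inequalities in (6.1) strictly. In particular, (6.14) covers the boundary cases $t=t_0$ and $w_k=0$. Thus (6.1) persists slightly beyond $T_J$. By maximality, $w_J(T_J)=0$.

The upper bounds in the proposition follow from Step 2, (6.6)–(6.8) and Lemma 4(c). For small $\delta$, (6.6) gives $\max_y|Z_k|\ge c_M$, so Lemma 4(d) gives the lower bound.

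Finally, $w_k\ge\omega_k-\varepsilon\ge-k$. By (6.9) and (6.6), on $\Omega_k(t)$ we have $|x|\le Ae^{-k}$ and $|B|\le Ae^{\varepsilon k}$. This proves the last assertion. ∎

## 7. Uniqueness and passage to the limit

**Lemma 6.** *Strong solutions of (1.1), and of (1.3), are unique.*

*Proof.* We first check that $W$ acts by multiplication on $H^{\pm1/2}$. Let $f\in W$. Interpolation between $L^p$ and $L^\infty$ gives

$$
\|f(\cdot+h)-f\|_{2d}\le C|h|^{\frac12+s-\frac dp}\|f\|_W .
$$

Using the difference norm of $H^{1/2}$ and the embedding $H^{1/2}\subset L^{2d/(d-1)}$, we get $\|f\psi\|_{H^{1/2}}\le C\|f\|_W\|\psi\|_{H^{1/2}}$. The case $H^{-1/2}$ follows by duality. Likewise, composition with a measure-preserving bi-Lipschitz map is bounded on $H^{\pm1/2}$.

Let $(u,B)$ and $(\tilde u,\tilde B)$ be strong solutions on $[0,T']$ with the same data. Put $U=u-\tilde u$ and $V=B-\tilde B$. Then

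$$
\partial_tV+u\cdot\nabla V=V\cdot\nabla u+\partial_a\big(\tilde B^aU-U^a\tilde B\big).
$$

Since $\nabla u\in L^1_tW$, Duhamel's formula along the flow of $u$ and Gronwall's inequality give

$$
\|V(t)\|_{H^{-1/2}}^2\le C\int_0^t\|\tilde B\otimes U\|_{H^{1/2}}^2. \tag{7.1}
$$

For (1.1), we have
$$\partial_tU-\Delta U=\mathbb P\operatorname{div}(V\otimes B+\tilde B\otimes V-U\otimes u-\tilde u\otimes U).$$
Also $u,\tilde u\in L^2_tW$, because $\|u\|_W\le C(\|u\|_2+\|\nabla u\|_p)$. The energy estimate in $H^{-1/2}$ and Gronwall's inequality give
$$\int_0^t\|U\|_{H^{1/2}}^2\le C\int_0^t\|V\|_{H^{-1/2}}^2.$$

For (1.3), convolution with $\nabla G$ has a locally integrable symbol of degree $-1$. It therefore maps compactly supported $H^{-1/2}$ distributions to $H^{1/2}_{\rm loc}$. This gives $\|\tilde B\otimes U\|_{H^{1/2}}\le C\|V\|_{H^{-1/2}}$.

In both cases (7.1) and Gronwall's inequality give $V=0$, and then $U=0$. ∎

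**Proof of Theorems 1 and 2.** Let $(u^J,B^J)$ be the solutions of Proposition 5 with $\kappa=\kappa_J$. For Theorem 1, take $\kappa_J=\mu^2\le\kappa_0$. For Theorem 2, let $\kappa_J\to0$.

Pass to a subsequence along which $T_J\to T\le A$. The lower bound of Proposition 5 at $t=0$ gives $T\ge\varepsilon/(A\|b\|_\infty^2)>0$.

Fix $T'<T$. In what follows, constants may depend on $T'$ and on the fixed parameters, but not on large $J$. We omit the index $J$ in the estimates.

*Bounds in $W$.* On $[0,T']$, the fields $u$, $\nabla u$ and $B$ are uniformly bounded, so the flows are uniformly bi-Lipschitz. The energy identity

$$
\kappa\|u(t)\|_2^2+\|B(t)\|_2^2+2\int_0^t\|\nabla u\|_2^2=\|B(0)\|_2^2
$$

then gives $\|\kappa u\otimes u\|_{W^{1,p}}\le C\kappa\|u\|_p\le C$. Apply (2.3) with $q=p$ to $u$ and to its spatial differences. We obtain

$$
\int_0^t\|\nabla u\|_W^p\le C\int_0^t\|B\otimes B-\kappa u\otimes u\|_W^p\le C+C\int_0^t\|B\|_W^p .
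$$

On the other hand, the identity $B(t)\circ X(t)=B(0)+\int_0^t(B\cdot\nabla u)\circ X$ gives

$$
\|B(t)\|_W\le C+C\int_0^t\big(\|B\|_W+\|\nabla u\|_W\big).
$$

By Gronwall's inequality, $B^J$ is bounded in $L^\infty(0,T';W)$ and $\nabla u^J$ is bounded in $L^p(0,T';W)$.

*Compactness.* The $B^J$ have a common compact support and are uniformly Hölder continuous in $x$. They are uniformly Lipschitz in time along trajectories, which have bounded speed. By the Arzelà–Ascoli theorem and a diagonal argument, a subsequence converges uniformly on $[0,T']\times\mathbb R^d$ for every $T'<T$. We may also assume that $u^J$ converges weak-$*$ in $L^\infty$. The limit $(u,B)$ solves the induction equation with datum $b$.

If $\kappa_J=\mu^2$, then $\partial_tu^J$ is bounded in $L^2(0,T';H^{-1})$. So $u^J$ converges locally uniformly, and the limit solves (2.1) with $u(0)=0$.

If $\kappa_J\to0$, the inertial terms tend to zero in distributions. The limit $u\in L^\infty_tL^6$ solves the steady Stokes system, so $u=G*\operatorname{div}(B\otimes B)$ by Liouville's theorem.

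*Blow-up.* In both cases the limit is a strong solution on $[0,T)$ and inherits the upper bounds of Proposition 5. Since $B^J\to B$ uniformly and $e^{-\beta z_J}\to0$, it also satisfies

$$
\|B(t)\|_\infty^2\ge\frac{\varepsilon}{A\,(T-t)},\qquad 0\le t<T.
$$

By Lemma 6 and the embedding $W\subset L^\infty$, no strong solution with the same data exists beyond $T$. This proves Theorem 2. Undoing the rescaling gives Theorem 1, with $T_*=T/\mu^2$ and $\mu_0=\kappa_0^{1/2}$. ∎
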